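\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\vv}{{\bm v}}
\newcommand{\BB}{{\bm B}}
\newcommand{\hh}{{\bm h}}
\newcommand{\XX}{{\bm X}}
\newcommand{\FF}{{\bm F}}
\newcommand{\ee}{{\bm e}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[2]{\medskip\noindent{\it Step #1: #2}.}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf Magnetic relaxation without an equilibrium limit}

\bigskip\bigskip

{\small
\noindent{\bf Abstract}.
A viscous, perfectly conducting, incompressible fluid is expected to drive its
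magnetic field towards a magnetostatic equilibrium. This expectation is
disproved for fields of finite energy. Viscous non-resistive
magnetohydrodynamics on the three-dimensional torus is considered, with or
without inertia, and with Stokes viscosity or a hyperviscosity of any integer
order. A global solution satisfying the energy equality is constructed whose
velocity tends to zero and whose magnetic field converges weakly, but not
strongly, to a field that is not an equilibrium. The initial field is an
arbitrarily small smooth perturbation of a bounded equilibrium with three
current sheets. In the quasistatic case with enough hyperviscosity, this is
the only weak solution with these data. In dimensions five and higher the
counterexample is smooth; for smooth data in dimension three the question
stays open. The construction writes the problem in rates, eliminates the
distortion that the energy does not see, and recovers it a posteriori.

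\medskip
\noindent{\it AMS Subject Classification:} 35B40, 35Q35, 35Q49, 76W05.
}

\section{Introduction}

In a perfectly conducting fluid the magnetic field is carried by the flow, so
that its lines never reconnect, while viscosity removes energy as long as the
fluid moves. On this observation V.I.\,Arnold \cite{Arn} and H.K.\,Moffatt
\cite{Mof85} based the programme of {\it magnetic relaxation}, cf.\ also
\cite{AK,Mof21}. A divergence-free field should evolve towards a magnetostatic
equilibrium, i.e.\ a steady solution of the Euler equations, which may contain
current sheets. Yet the energy balance provides only weak limit points of the
field as $t\to\infty$, and the equilibrium condition is quadratic. Two questions
have therefore remained open, cf.\ \cite{BFV,Nun}: {\it are these limit points
equilibria, and is the convergence strong?}

The closest earlier work is that of R.\,Beekie, S.\,Friedlander, and V.\,Vicol
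\cite{BFV}. For the quasistatic model with dissipation $(-\Delta)^\gamma$,
$\gamma>1+d/2$, they proved that regular solutions are global and that the
velocity tends to zero. They also found solutions with unbounded growth of the
current, and they left the nature of the limit of the field open. Dissipative
weak solutions of a planar model were constructed in \cite{Bre}. An equilibrium
is obtained in the limit after a Voigt regularization \cite{CP}, which however
changes the transport law. The obstructions in \cite{CV,EP} exclude regular
equilibria with the topology of the initial field and do not concern weak
limits. To our knowledge, no relaxing solution with a non-equilibrium limit was
known.

We answer both questions negatively for fields of finite energy in dimension
three, also for Moffatt's original model with inertia and Stokes viscosity.
For smooth fields, we answer the second question negatively if $d\ge4$ and the
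first one if $d\ge5$; see Theorem~\ref{thm}. The ingredients are:
\begin{itemize}
\item[---] a {\it formulation in rates}, from which the distortion invisible to
the stored energy is eliminated and afterwards {\it reconstructed by
transport}; this resembles T.\,Roub\'\i\v cek's treatment of the plastic
distortion in Eulerian hypoplasticity \cite{Rou},
\item[---] {\it higher gradients in the dissipation} but not in the energy, as
in \cite{NS,Rou}, which make the velocity Lipschitz and thus identify our
solution as the only one,
\item[---] the {\it two-and-a-half-dimensional solutions} used in \cite{BFV},
\item[---] a {\it wavy jet} obtained from an overdetermined eigenvalue problem
solved by F.\,Schlenk and P.\,Sicbaldi \cite{SS}, and
\item[---] an infinite sequence of {\it ever weaker vortices}, placed so that
the displacements caused by their relaxation add up to an unbounded shear of the
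jet.
\end{itemize}
The last item is the main new point. In \cite{Rou} the eliminated variable is
harmless, because the time interval is finite. On an infinite interval it can
diverge although all rates tend to zero, and it then mixes the field. The
oscillations are thus created by the evolution of a single solution, in contrast
to oscillations inherited from a sequence of initial data as in \cite{Tza}.

Section~\ref{sec-classic} recalls the model and its energetics.
Section~\ref{sec-rate} derives the rate form and the reconstruction formula.
The theorem is stated and proved in Section~\ref{sec-anal}. We work on the torus
and with an integer $\gamma$, which makes the dissipation local. Our
three-dimensional counterexample has tangential discontinuities, like the
equilibria envisaged in \cite{Mof85}, and the method does not remove them, cf.\
Remark~\ref{rem-open}.

The following symbols are used throughout:
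\begin{center}\small
\begin{tabular}{ll}
\hline
$\vv$ velocity & $\hh$ planar equilibrium, $D=\hh{\cdot}\nabla$\\
$\BB$ magnetic field & $w$, $g$ vertical velocity and vertical field\\
$\varrho\ge0$ constant mass density & $W$ vertical displacement\\
$\gamma\ge1$ order of the viscosity & $\sigma=\pm1$ orientation of field lines\\
$\XX_t$ flow of $\vv$, $\FF=\nabla\XX_t$ & $\T=\R/2\pi\mathbb Z$\\
\hline
\end{tabular}
\end{center}

\section{Magnetic relaxation classically}\label{sec-classic}

On the torus $\T^d$, we consider the system
\begin{subequations}\label{MHD}
\begin{align}
&\varrho\big(\partial_t\vv+(\vv{\cdot}\nabla)\vv\big)+(-\Delta)^\gamma\vv+\nabla p
=\dv(\BB{\otimes}\BB),&&\dv\vv=0,\label{MHD1}\\
&\partial_t\BB+(\vv{\cdot}\nabla)\BB=(\BB{\cdot}\nabla)\vv,&&\dv\BB=0,\label{MHD2}
\end{align}
\end{subequations}
where $p$ is the total pressure and $\vv$ has zero mean. For $\varrho>0$ and
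$\gamma=1$ this is the {\it viscous non-resistive magnetohydrodynamics} of
\cite{Mof85}. For $\varrho=0$ it is the {\it quasistatic} model of \cite{BFV}.

Testing \eqref{MHD1} by $\vv$ and \eqref{MHD2} by $\BB$ gives, formally, the
{\it energy dissipation balance}
\begin{align}\label{energy}
\frac{\mathrm d}{\mathrm dt}\int_{\T^d}\frac\varrho2|\vv|^2+\frac12|\BB|^2\dd x
+\int_{\T^d}|\nabla^\gamma\vv|^2\dd x=0 .
\end{align}
If $\BB(t)$ converges strongly in $L^2$ as $t\to\infty$, time averaging of
\eqref{MHD1} shows that its limit solves
\begin{align}\label{equil}
\dv(\BB{\otimes}\BB)=\nabla p,\qquad\dv\BB=0 .
\end{align}
The balance \eqref{energy} alone gives only weak compactness of $\BB(t)$.

\begin{remark}[{\sl The analogy with large-strain solids}]
Equation \eqref{MHD2} is solved by Cauchy's formula $\BB\circ\XX_t=\FF\BB_0$.
Thus \eqref{MHD} describes a Kelvin--Voigt solid with the degenerate stored
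energy $\frac12|\FF\BB_0|^2$. This energy does not change when $\FF$ is
multiplied from the right by a distortion that fixes $\BB_0$. Such distortions
correspond to the plastic distortion in \cite{Rou}. Moreover, the stress
$\BB{\otimes}\BB$ does not depend on the orientation of the individual field
lines.
\end{remark}

\section{Rate form and reconstruction}\label{sec-rate}

Let $d=3$ and write $x=(y,z)$ with $y=(x_1,x_2)\in\T^2$. Fix a bounded planar
solution $\hh=\hh(y)$ of \eqref{equil} and put $D=\hh{\cdot}\nabla$. The ansatz
\begin{align}\label{ansatz}
\vv=w(t,y)\ee_3,\qquad\BB=\sigma(t,x)\big(\hh(y),g(t,y)\big),\qquad\sigma=\pm1,
\end{align}
reduces \eqref{MHD} to the {\it linear system in rates}
\begin{align}\label{rate}
\varrho\,\partial_tw+(-\Delta)^\gamma w=\dv(g\hh),\qquad\partial_tg=Dw ,
\end{align}
provided that $\sigma$ is transported by the flow and is initially constant
along field lines. Neither $\sigma$ nor the flow occurs in \eqref{rate}. Both
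are recovered {\it a posteriori} from the displacement:
\begin{align}\label{reconstruct}
W(t)=\int_0^tw\dd s,\qquad\XX_t(y,z)=\big(y,z+W(t,y)\big),\qquad
\sigma(t)=\sigma_0\circ\XX_t^{-1}.
\end{align}
Since $g=g_0+DW$, the energy controls only the derivative of $W$ along the lines
of $\hh$. We will choose $\hh$ and $g_0$ so that $w$ and $g$ tend to zero while
the derivative of $W$ across the lines diverges in a fixed region. There,
$\sigma(t)$ converges weakly to its vertical average $\overline\sigma$.

\begin{remark}[{\sl The two mechanisms}]
The following heuristics guide the proof but are not used in it. A vortex of
amplitude $\epsilon$ relaxes in a time of order $\epsilon^{-2}$, but the
displacement it causes need not be small, and viscosity transmits this
displacement to distant field lines. So infinitely many weak vortices can shear
a jet without bound. If the jet were straight, the averaged field
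$\overline\sigma\hh$ would still be an equilibrium. In a curved jet, averaging
changes the tension of the lines by the factor $\overline\sigma^2$, and no
pressure can balance the resulting force.
\end{remark}

\section{Analysis -- failure of relaxation}\label{sec-anal}

We denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the scalar product and the norm of
$L^2$. The space $V=H^\gamma(\T^2)/\R$ carries the scalar product
\[
\langle\phi,\widetilde\phi\rangle
=\int_{\T^2}\nabla^\gamma\phi:\nabla^\gamma\widetilde\phi\dd y
\]
and the norm $\|\cdot\|_V$. In $L^2$-products, elements of $V$ are represented
by functions with zero mean, so that $\|\phi\|\le\|\phi\|_V$. We write
$\nabla^\perp=(-\partial_2,\partial_1)$.

We need the planar case of the following result, here rescaled so that the strip
fits into the torus.

\begin{lemma}[F.\,Schlenk and P.\,Sicbaldi {\cite[Thm.\,1.1]{SS}}]\label{lem-SS}
There are a nonconstant $\eta\in C^2(\T)$ with $0<\eta\le1$, constants
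$\lambda,q>0$, and a function $\psi\in C^2(\overline J)$ on the strip
$J=\{y\in\T^2;\ |x_1|<\eta(x_2)\}$ such that
\[
\psi>0\ \text{ and }\ \Delta\psi+\lambda\psi=0\ \text{ in }J,\qquad
\psi=0\ \text{ and }\ |\nabla\psi|=q\ \text{ on }\partial J .
\]
\end{lemma}

\begin{definition}[Weak solutions and equilibria]\label{def}
A pair $(\vv,\BB)$ of divergence-free fields, where
$\vv\in L^2(0,\infty;H^\gamma)$ has zero mean and
$\sqrt\varrho\,\vv,\BB\in L^\infty(0,\infty;L^2)$, is a weak solution of
\eqref{MHD} with the data $(\vv_0,\BB_0)$ if
\begin{subequations}\label{weak}
\begin{align}
&\iint\varrho\vv{\cdot}\partial_t\Phi
+(\varrho\vv{\otimes}\vv-\BB{\otimes}\BB){:}\nabla\Phi
-\nabla^\gamma\vv{:}\nabla^\gamma\Phi\dd x\dd t=-(\varrho\vv_0,\Phi(0)),\label{weak1}\\
&\iint\BB{\cdot}\partial_t\Psi+\BB{\cdot}(\vv{\cdot}\nabla)\Psi
-\vv{\cdot}(\BB{\cdot}\nabla)\Psi\dd x\dd t=-(\BB_0,\Psi(0))\label{weak2}
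\end{align}
\end{subequations}
for all $\Phi,\Psi\in C_{\rm c}^\infty([0,\infty){\times}\T^d;\R^d)$ with
$\dv\Phi=0$. A field $\BB\in L^2(\T^d;\R^d)$ is an equilibrium if \eqref{equil}
holds in the sense of distributions for some $p$.
\end{definition}

\begin{theorem}[Failure of magnetic relaxation]\label{thm}
Let $\varrho\ge0$, let $\gamma\ge1$ be an integer, and let $\vv_0=\bm0$. Then:
\begin{itemize}
\item[\rm(i)] For $d=3$ there is a bounded equilibrium $\BB_*$, smooth away from
three disjoint $C^2$-tori, with the following property. For every $m\in\mathbb N$
and $\delta>0$ there is $\BB_0$ with $\BB_0-\BB_*\in C^\infty$ and
$\|\BB_0-\BB_*\|_{C^m}\le\delta$, and a weak solution which satisfies
\eqref{energy} integrated over any $[0,t]$, such that, as $t\to\infty$,
\begin{align}\label{loss}
\|\vv(t)\|\to0,\qquad\BB(t)\rightharpoonup\BB_\infty\ \text{ in }L^2,\qquad
\|\BB_\infty\|<\lim_{t\to\infty}\|\BB(t)\|,
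\end{align}
and $\BB_\infty$ is not an equilibrium.
\item[\rm(ii)] For $d\ge5$ the same holds with $\BB_*$ and $(\vv,\BB)$ of class
$C^\infty$. For $d=4$, \eqref{loss} holds for such smooth solutions.
\item[\rm(iii)] For $d=3$ there are smooth global solutions, starting arbitrarily
$C^m$-close to a smooth equilibrium, whose flow maps $\XX_t$ converge in measure
along no sequence $t\to\infty$.
\item[\rm(iv)] If $d=3$, $\varrho=0$, and $\gamma\ge3$, every $\BB_0\in L^2$ admits
at most one weak solution. In particular, the solution in {\rm(i)} is then unique.
\end{itemize}
\end{theorem}

\begin{proof}
The proof has nine steps. Steps~2--6 apply to both jets of Step~1.

\step{1}{two jets}
Each jet is a bounded planar equilibrium $\hh_0$ which is smooth in a strip
$J=\{|x_1|<\eta(x_2)\}$ and vanishes outside it. The right edge of $J$ has a collar
$Q\subset J$ with a smooth function $\psi:Q\to(0,c_1)$ without critical points,
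which tends to $0$ at that edge. The level sets of $\psi$ in $Q$ are closed field
lines on which $\hh_0\ne\bm0$. The set $N=\T^2\setminus\overline J$ is connected.

The {\it straight jet} is $\hh_0=\beta(x_1)\ee_2$, where $\beta\in C^\infty(\T)$ is
positive on $(-1,1)$ and zero elsewhere. Here $\eta=1$, $Q=\{0<x_1<1\}$, and
$\psi=1-x_1$.

The {\it wavy jet} is $\hh_0=\nabla^\perp\psi$ in $J$, with $J$ and $\psi$ from
Lemma~\ref{lem-SS}. In $J$ we have
\begin{align}\label{P0}
(\hh_0{\cdot}\nabla)\hh_0=\tfrac12\nabla|\nabla\psi|^2-\Delta\psi\,\nabla\psi
=\nabla P_0,\qquad P_0=\tfrac12\big(|\nabla\psi|^2+\lambda\psi^2-q^2\big).
\end{align}
On $\partial J$, the field $\hh_0$ is tangential and $P_0=0$. So the extensions of
$\hh_0$ and $P_0$ by zero solve \eqref{equil} on $\T^2$. For small $c_1$, let $Q$ be
the component of $\{0<\psi<c_1\}$ adjacent to the right edge.

Put $\bm n=\nabla\psi/|\nabla\psi|$. On the edge,
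$0=\Delta\psi=\partial_{\bm n}|\nabla\psi|+q\varkappa$, where $\varkappa=\dv\bm n$
is the signed curvature. Hence $|\nabla\psi|=q-\varkappa\psi+o(\psi)$ along each
normal. The curvature of a nonconstant periodic graph takes both signs. After
decreasing $c_1$, we thus have for the wavy jet
\begin{align}\label{speed}
|\hh_0|\ \text{ is nonconstant on every level set of $\psi$ in $Q$.}
\end{align}

\step{2}{the problem in rates}
Let $\hh\in L^\infty$ be a planar equilibrium and $g_0\in L^2(\T^2)$. The operator
$D:V\to L^2$ is bounded. Let $K$ be its kernel and $\Pi$ the orthogonal projection
of $V$ onto $K$. We solve \eqref{rate} in the form
\begin{align}\label{rate-weak}
\varrho\frac{\mathrm d}{\mathrm dt}(w,\phi)+\langle w,\phi\rangle+(g,D\phi)=0
\quad\forall\phi\in V,\qquad g=g_0+DW,\qquad\varrho w(0)=0 .
\end{align}
For $\varrho=0$ this is a linear differential equation for $W$ in $V$ with a
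bounded operator. For $\varrho>0$ the Galerkin method gives a unique solution with
$w\in L^2(0,\infty;V)$ and $\partial_tw\in L^2_{\rm loc}([0,\infty);V^*)$. In both
cases the test by $w$ is legitimate and gives
\begin{align}\label{lin-energy}
\varrho\|w(t)\|^2+\|g(t)\|^2+2\int_0^t\|w\|_V^2\dd s=\|g_0\|^2 .
\end{align}
In particular, $\|W(t)\|_V\le\sqrt t\,\|g_0\|$. Tests by elements of $K$ give
\begin{align}\label{orth}
\langle W(t),\kappa\rangle=-\varrho(w(t),\kappa)\qquad\forall\kappa\in K .
\end{align}

Suppose now that $g_0=-D\phi$ with some $\phi\in V$. We claim that
\begin{subequations}\label{lin}
\begin{align}
&\|W(t)-\phi\|_V\le\|\phi\|_V+3\sqrt\varrho\,\|g_0\|\qquad\text{for all }t\ge0,\label{lin1}\\
&\varrho\|w(t)\|^2+\|g(t)\|^2\to0\ \ \text{ and }\ \
W(t)\rightharpoonup\phi-\Pi\phi\ \text{ in }V\ \text{ as }t\to\infty.\label{lin2}
\end{align}
\end{subequations}
Put $Z=W-\phi$, so that $g=DZ$. The test by $Z$ yields
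\[
\frac12\|Z(t)\|_V^2+\int_0^t\|g\|^2\dd s
=\frac12\|\phi\|_V^2-\varrho(w(t),Z(t))+\varrho\int_0^t\|w\|^2\dd s .
\]
With $A=\sqrt\varrho\,\|g_0\|$, \eqref{lin-energy} then gives
$\|Z\|_V^2\le\|\phi\|_V^2+2A\|Z\|_V+A^2$, whence \eqref{lin1}. The same identity
shows that $\varrho\|w\|^2+\|g\|^2$ is integrable on $(0,\infty)$. Being
nonincreasing, it tends to zero. Every weak limit point $W_\infty$ of $W(t)$
therefore satisfies $W_\infty-\phi\in K$ and, by \eqref{orth}, $W_\infty\perp K$.
This proves \eqref{lin2}.

\step{3}{a functional measuring the shear}
Define the closed subspaces
\[
K_0=\{\phi\in V;\ \hh_0{\cdot}\nabla\phi=0\},\qquad
K_{\rm c}=\{\phi\in K_0;\ \nabla\phi=0\text{ in }N\}.
\]
Choose $\kappa_0\in C^\infty(\T^2)$ which equals $1$ near the right edge of $J$, is
a function of $\psi$ in $Q$, and vanishes near $\overline{J\setminus Q}$. Then
$\kappa_0\in K_0$. Let $\kappa_{\rm c}$ be its orthogonal projection onto
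$K_{\rm c}$, and put $\kappa_*=\kappa_0-\kappa_{\rm c}$.

The function $\kappa_*$ is not constant in $Q$. Indeed, otherwise
$\nabla^\gamma\kappa_*:\nabla^\gamma\kappa_0=0$ a.e.\ in $J$, so that
\[
0=\langle\kappa_*,\kappa_{\rm c}\rangle
=\int_J\nabla^\gamma\kappa_*:\nabla^\gamma(\kappa_0-\kappa_*)\dd y
=-\int_J|\nabla^\gamma\kappa_*|^2\dd y .
\]
Then $\kappa_*$ would be locally a polynomial in the connected set $J$, hence
constant there. The traces of $\kappa_{\rm c}$ on the two edges would differ by $1$,
although $\kappa_{\rm c}\in H^1(\T^2)$ is constant in $N$. This is impossible.

Fix a compact interval $I\subset(0,c_1)$ such that $\kappa_*$ is not constant in
$Q_I=\{y\in Q;\ \psi(y)\in I\}$. With $\overline\kappa_*$ denoting the mean of
$\kappa_*$ over $Q_I$, put
\begin{align}\label{ell}
\ell(\phi)=\int_{Q_I}(\kappa_*-\overline\kappa_*)\phi\dd y .
\end{align}
Then $\ell(1)=0$ and $\ell(\kappa_*)>0$. Let $k\in V$ be such that
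$\ell=\langle k,\cdot\rangle$.

\step{4}{placing the vortices}
We choose inductively discs $U_1,U_2,\dots$ with disjoint closures in $N$ and smooth
equilibria $\hh_i$ supported in $U_i$. Suppose that $j\ge0$ of them have been chosen,
and put
\[
K_j=\{\phi\in V;\ \hh_i{\cdot}\nabla\phi=0\text{ for }0\le i\le j\},\qquad
N_j=N\setminus(\overline U_1\cup\dots\cup\overline U_j).
\]
Let $k_j$ be the orthogonal projection of $k$ onto $K_j$, i.e.\ the unique minimizer
of $\frac12\|\phi\|_V^2-\ell(\phi)$ on $K_j$. Functions from $C_{\rm c}^\infty(N_j)$
belong to $K_j$ and are annihilated by $\ell$. So $\Delta^\gamma k_j=0$ in $N_j$, and
$k_j$ is smooth there.

We show that $k_j$ is not constant in the connected set $N_j$. Suppose it is.
Replacing $k_j$ by this constant in the discs gives an element of
$K_{\rm c}\subset K_j$ with the same value of $\ell$ and no larger norm. By uniqueness
of the minimizer, $k_j\in K_{\rm c}$. Take $\vartheta\in C_{\rm c}^\infty(N)$ equal
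to $1$ on the discs. Then $(1-\vartheta)\kappa_*\in K_j$. As $\nabla k_j=0$ in $N$
and $\kappa_*\perp K_{\rm c}$, we reach the contradiction
\[
0<\ell(\kappa_*)=\ell\big((1-\vartheta)\kappa_*\big)
=\big\langle k_j,(1-\vartheta)\kappa_*\big\rangle=\langle k_j,\kappa_*\rangle=0 .
\]

Hence $\nabla k_j(y_{j+1})\ne\bm0$ at some $y_{j+1}\in N_j$. Let $U_{j+1}$ be a small
disc centred at $y_{j+1}$ with closure in $N_j$, and put
\[
\hh_{j+1}(y)=\varOmega_{j+1}\big(|y-y_{j+1}|^2\big)\,(y-y_{j+1})^\perp,
\]
where $\varOmega_{j+1}$ is smooth, $\varOmega_{j+1}(0)=1$, and the support of
$\hh_{j+1}$ lies in $U_{j+1}$. This field is an equilibrium with a radial pressure.
The function $\hh_{j+1}{\cdot}\nabla k_j$ does not vanish identically near $y_{j+1}$,
so $k_{j+1}\ne k_j$. As the spaces $K_j$ decrease, we can define
\begin{align}\label{aj}
a_j=\|k_{j-1}-k_j\|_V^{-2}=\big(\|k_{j-1}\|_V^2-\|k_j\|_V^2\big)^{-1}>0,\qquad j\ge1.
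\end{align}

\step{5}{amplitudes and divergence of the displacement}
With $\epsilon_i>0$ to be chosen, put
\begin{align}\label{data}
\hh=\hh_0+\sum_{i\ge1}\epsilon_i\hh_i,\qquad
g_0^j=-Dk_{j-1}=-\sum_{i\ge j}\epsilon_i\hh_i{\cdot}\nabla k_{j-1},\qquad
g_0=\sum_{j\ge1}a_jg_0^j .
\end{align}
The supports of the $\hh_i$ are disjoint. Hence $K=\bigcap_jK_j$, and the operator
$D_j=(\hh_0+\sum_{1\le i\le j}\epsilon_i\hh_i){\cdot}\nabla$ has the kernel $K_j$
and satisfies $\|D_j\phi\|\le\|D\phi\|$.

Suppose that $\epsilon_1,\dots,\epsilon_{j-1}$ have been fixed. The element
$k-k_{j-1}$ lies in $K_{j-1}^\perp$, which is the closure of the range of the adjoint
$D_{j-1}^*:L^2\to V$. So we can choose first $\zeta_j\in L^2$ and then $\tau_j>0$ with
\begin{subequations}\label{choice}
\begin{align}
&a_j\big(2\|k\|_V+1\big)\,\|k-k_{j-1}-D_{j-1}^*\zeta_j\|_V\le2^{-j-1},\label{choice1}\\
&3\sqrt\varrho\,\tau_j\le1,\qquad
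a_j\tau_j\big(1+3\sqrt\varrho\,\|k\|_V+2\|\zeta_j\|\big)\le2^{-j-1}.\label{choice2}
\end{align}
Finally, we take $\epsilon_j>0$ so small that
\begin{align}
&\epsilon_j\|\hh_j{\cdot}\nabla k_{i-1}\|\le2^{-j}\tau_i\qquad\text{for }1\le i\le j,\label{choice3}\\
&\epsilon_j\|\hh_j\|_{C^{m+j}}
+\epsilon_j\sum_{i=1}^ja_i\|\hh_j{\cdot}\nabla k_{i-1}\|_{C^{m+j}}\le2^{-j}\delta .
\label{choice4}
\end{align}
\end{subequations}
The last sum is finite because $k_{i-1}$ is smooth near $\overline U_j$ for $i\le j$.

By \eqref{choice4}, the field $(\hh-\hh_0,g_0)$ is smooth, vanishes in $J$, and has
$C^m$-norm at most $\delta$. The field $\hh$ is an equilibrium, being a uniform limit
of sums of disjointly supported equilibria. By \eqref{choice2} and \eqref{choice3},
$\|g_0^j\|\le\tau_j$ and $\sum_ja_j\tau_j<\infty$.

Let $(w^j,g^j,W^j)$ and $(w,g,W)$ solve \eqref{rate-weak} with the data $g_0^j$ and
$g_0$, respectively. By linearity and \eqref{lin-energy}, $W(t)=\sum_ja_jW^j(t)$ in
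$V$, and similarly for $g$ and $\sqrt\varrho\,w$ in $L^2$, here uniformly in time.
Thus \eqref{lin2} gives
\begin{align}\label{decay}
\|g(t)\|\to0\quad\text{and}\quad\|w(t)\|\to0 ;
\end{align}
for $\varrho=0$ the second assertion follows from $w=-D^*g$.

Next we apply \eqref{lin1} with $\phi=k_{j-1}$, together with \eqref{lin-energy}.
For all $t\ge0$, we get
\begin{gather*}
\langle k_{j-1},W^j\rangle
\ge\|k_{j-1}\|_V^2-\|k_{j-1}\|_V\|W^j-k_{j-1}\|_V\ge-3\sqrt\varrho\,\|k\|_V\tau_j,\\
\|W^j\|_V\le2\|k\|_V+1,\qquad\|D_{j-1}W^j\|\le\|g^j-g_0^j\|\le2\tau_j .
\end{gather*}
Inserting these bounds into
\[
\ell(W^j)=\langle k_{j-1},W^j\rangle
+\langle k-k_{j-1}-D_{j-1}^*\zeta_j,W^j\rangle+(\zeta_j,D_{j-1}W^j)
\]
and using \eqref{choice1} and \eqref{choice2}, we obtain
\begin{align}\label{lower}
a_j\,\ell(W^j(t))\ge-2^{-j}\qquad\text{for all }t\ge0 .
\end{align}
On the other hand, $\Pi k_{j-1}=\Pi k$ and $\|\Pi k\|_V\le\|k_j\|_V$. So \eqref{lin2}
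and \eqref{aj} give
\[
\lim_{t\to\infty}a_j\,\ell(W^j(t))=a_j\big(\|k_{j-1}\|_V^2-\|\Pi k\|_V^2\big)\ge1 .
\]
Use this for $j\le n$ and \eqref{lower} for $j>n$. It follows that
$\liminf_{t\to\infty}\ell(W(t))\ge n-1$ for every $n$, i.e.
\begin{align}\label{diverge}
\ell(W(t))\to\infty\qquad\text{as }t\to\infty .
\end{align}

\step{6}{phase mixing}
Let $\overline W(t,c)$ be the mean of $W(t)$ over the closed curve $\{\psi=c\}$ in $Q$.
In $J$ we have $g=DW$, and $|\hh_0|$ is bounded away from zero in $Q_I$. The
Poincar\'e inequality along these curves and \eqref{decay} give
\begin{align}\label{poincare}
\|W(t)-\overline W(t,\psi)\|_{L^2(Q_I)}\le C\|g(t)\|\to0 .
\end{align}
For a smooth $f$ compactly supported in the interior of $I$, the function $f(\psi)$,
extended by zero outside $Q_I$, belongs to $K$. By \eqref{orth}, \eqref{decay},
\eqref{poincare}, and the coarea formula,
\begin{align}\label{ODE}
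\Big|\int_I\overline W(t)\,Mf\dd c\Big|\le o(1)\,\|f\|_{H^{2\gamma}(I)},\qquad
Mf(c):=\int_{\{\psi=c\}}\frac{(-\Delta)^\gamma[f(\psi)]}{|\nabla\psi|}\dd S ,
\end{align}
where $o(1)\to0$ as $t\to\infty$ independently of $f$. By density, \eqref{ODE} holds
for $f\in H_0^{2\gamma}(I)$.

Here $M$ is an ordinary differential operator of order $2\gamma$ with smooth
coefficients. Its leading coefficient
$(-1)^\gamma\int_{\{\psi=c\}}|\nabla\psi|^{2\gamma-1}\dd S$ does not vanish. The kernel
$\mathscr E$ of its formal adjoint thus consists of smooth functions and has dimension
$2\gamma$. It contains the constants, since
$\int_IMf\dd c=\int(-\Delta)^\gamma[f(\psi)]\dd y=0$ for the above test functions.

Let $E_t$ be the $L^2(I)$-projection of $\overline W(t)$ onto $\mathscr E$. Solve
$Mf=\overline W(t)-E_t$ with zero Cauchy data at the left end of $I$. The right-hand
side is orthogonal to $\mathscr E$, so by the Green formula the Cauchy data vanish at
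the right end too. Thus $f\in H_0^{2\gamma}(I)$ and
$\|f\|_{H^{2\gamma}}\le C\|\overline W(t)-E_t\|$. Using this $f$ in \eqref{ODE}, we find
$\|\overline W(t)-E_t\|\to0$. With \eqref{poincare}, this gives
\begin{align}\label{profile}
\|W(t)-E_t(\psi)\|_{L^2(Q_I)}\to0 .
\end{align}
By \eqref{diverge} and $\ell(1)=0$, it follows that $S_t:=\max_I|E_t'|\to\infty$.

Since $\mathscr E$ is finite-dimensional, any sequence $t\to\infty$ has a subsequence
along which $E_t'/S_t\to E'$ in $C^1(I)$ with a nonconstant $E\in\mathscr E$. The
function $E'$ has finitely many zeros. Indeed, at an accumulation point $c$ of zeros,
$E-E(c)\in\mathscr E$ would have zero Cauchy data and would vanish identically. If
$\varphi\in C^1(I)$ vanishes near these zeros and near $\partial I$, integration by parts
gives $\int_I\varphi\,{\rm e}^{{\rm i}nE_t}\dd c=O(1/S_t)$ for each integer $n\ne0$.
Such $\varphi$ are dense in $L^2(I)$, and the sequence was arbitrary. By the coarea
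formula and \eqref{profile}, we conclude that
\begin{align}\label{phase}
{\rm e}^{{\rm i}nW(t)}\rightharpoonup0\ \text{ in }L^2(Q_I)\ \text{ as }t\to\infty,
\qquad n\ne0 .
\end{align}
Expanding in a Fourier series in $z$, we obtain for every $\chi\in L^2(I{\times}\T)$ that
\begin{align}\label{mixing}
\chi\big(\psi,z-W(t)\big)\rightharpoonup\overline\chi(\psi)\ \text{ in }
L^2(Q_I{\times}\T),\qquad\overline\chi(c):=\frac1{2\pi}\int_\T\chi(c,z)\dd z .
\end{align}

\step{7}{reconstruction and proof of {\rm(i)}}
Take the wavy jet. Let $c_0$ be the midpoint of $I$ and $0<r<\min(1,|I|/2)$. Put
$\chi=-1$ in the disc $\{(c-c_0)^2+z^2<r^2\}$ and $\chi=1$ outside it. Define
$\sigma_0=\chi(\psi,z)$ in $Q_I{\times}\T$ and $\sigma_0=1$ elsewhere, and set
\[
\BB_*=\sigma_0(\hh_0,0),\qquad\BB_0=\sigma_0(\hh,g_0)=\BB_*+(\hh-\hh_0,g_0).
\]
The field $(\hh_0,0)$ is tangent to the torus on which $\sigma_0$ jumps. So $\BB_*$ and
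$\BB_0$ are bounded and divergence-free, and $\BB_*$ is an equilibrium. It is smooth away
from this torus and the two components of $\partial J{\times}\T$, and it does not depend
on $m$ or $\delta$.

Define $(\vv,\BB)$ by \eqref{ansatz} and \eqref{reconstruct}. The fields
$\vv{\otimes}\vv$ and $\BB{\otimes}\BB$ do not depend on $z$ or on $\sigma$. Hence
\eqref{weak1} follows from \eqref{rate-weak} and the fact that $\hh$ is an equilibrium.
Similarly, \eqref{lin-energy} is the integrated form of \eqref{energy}.

The map $\XX_t$ is of class $H^1$, preserves the Lebesgue measure, and satisfies
$\BB\circ\XX_t=(\BB_0{\cdot}\nabla)\XX_t$. For a smooth scalar $\varphi$ we therefore have
\[
\int\BB{\cdot}\nabla\varphi\dd x=\int\BB_0{\cdot}\nabla(\varphi\circ\XX_t)\dd x=0 ,
\]
so that $\dv\BB=0$. Differentiating
$\int\BB{\cdot}\Psi\dd x=\int(\BB_0{\cdot}\nabla)\XX_t\cdot(\Psi\circ\XX_t)\dd x$ in time
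gives
\[
\frac{\mathrm d}{\mathrm dt}\int\BB{\cdot}\Psi\dd x
=\int\BB{\cdot}\big(\partial_t\Psi+(\vv{\cdot}\nabla)\Psi\big)\dd x
+\int(\BB_0{\cdot}\nabla w)\,\Psi_3\circ\XX_t\dd x .
\]
As $\BB_0$ is bounded and divergence-free and $w\,\Psi_3\circ\XX_t\in W^{1,1}$, the last
integral equals $-\int\vv{\cdot}(\BB{\cdot}\nabla)\Psi\dd x$. This proves \eqref{weak2}.

By \eqref{decay} and \eqref{mixing}, we have $\|\vv(t)\|\to0$ and
\[
\BB(t)\rightharpoonup\BB_\infty=\overline\sigma\,(\hh,0),\qquad
\lim_{t\to\infty}\|\BB(t)\|^2-\|\BB_\infty\|^2
=\int_{\T^3}(1-\overline\sigma^2)|\hh_0|^2\dd x>0 .
\]
Here $\overline\sigma=\overline\chi(\psi)$ in $Q_I$ and $\overline\sigma=1$ elsewhere. For
$c_0<c<c_0+r$, the function
\[
\overline\chi(c)=1-\tfrac2\pi\sqrt{r^2-(c-c_0)^2}
\]
is smooth and positive, with a positive derivative. In the corresponding part of $Q_I$,
\eqref{P0} gives $\dv(\BB_\infty{\otimes}\BB_\infty)=(\overline\chi(\psi)^2\nabla P_0,0)$.
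The third component of the curl of this field is
\[
(\overline\chi^2)'(\psi)\,\nabla^\perp\psi{\cdot}\nabla P_0
=\tfrac12(\overline\chi^2)'(\psi)\,\hh_0{\cdot}\nabla|\hh_0|^2 .
\]
By \eqref{speed}, it does not vanish identically. So $\BB_\infty$ is not an equilibrium.

\step{8}{smooth solutions and proof of {\rm(ii)} and {\rm(iii)}}
Now take the straight jet, so that $\hh$ and $g_0$ are smooth. Since $\gamma\ge1$, the
$H^s$-estimates of \eqref{rate} give, for every integer $s\ge0$ and some $c_s,C_s>0$,
\[
\frac{\mathrm d}{\mathrm dt}\big(\varrho\|w\|_{H^s}^2+\|g\|_{H^s}^2\big)
+c_s\|w\|_{H^{s+\gamma}}^2\le C_s\|g\|_{H^s}^2 .
\]
These estimates hold for Fourier--Galerkin approximations too. Hence $w$, $g$, and $W$ are
smooth. With $\sigma=1$ we obtain a smooth solution on $\T^3$ which starts $\delta$-close
to $(\hh_0,0)$. If $\XX_t$ converged in measure along a sequence $t\to\infty$, then
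${\rm e}^{{\rm i}W(t)}$ would converge strongly in $L^2$ to a function of modulus one. This
contradicts \eqref{phase} and proves (iii).

Let $0\ne\alpha\ge0$ be smooth with compact support in the interior of $I\times(-1,1)$. Put
\[
\alpha_1=\alpha(\psi,z-W),\qquad\alpha_2=\alpha(\psi,z-W+\pi),
\]
both extended by zero outside $Q_I{\times}\T$. Then $\alpha_1\alpha_2=0$. Since $g=DW$ in
$J$, we also have
\[
(\partial_t+w\partial_z)\alpha_i=0,\qquad(D+g\partial_z)\alpha_i=0,\qquad i=1,2 .
\]
For $d\ge5$, it follows that
\[
\vv=w\ee_3,\qquad\BB=(\hh,\,g,\,\alpha_1\cos x_5,\,\alpha_2,\,0,\dots,0)
\]
is a smooth solution of \eqref{MHD}. Indeed, the first three components do not involve
the others, the fourth and fifth components of $\BB$ are transported, and those of
$(\BB{\cdot}\nabla)\BB$ vanish. The same formula with $\hh=\hh_0$ and $g=W=0$ defines the
smooth equilibrium $\BB_*$. By \eqref{decay} and \eqref{mixing},
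\[
\BB(t)\rightharpoonup\BB_\infty
=\big(\hh,\,0,\,\overline\alpha(\psi)\cos x_5,\,\overline\alpha(\psi),\,0,\dots,0\big).
\]
The inequality in \eqref{loss} holds because $\alpha$ depends on $z$. Moreover,
$(\BB_\infty{\cdot}\nabla)\BB_\infty$ differs from a gradient by
$-\overline\alpha(\psi)^2\sin x_5\,\ee_4$. This field is nonzero and divergence-free, hence
not a gradient on the torus. So $\BB_\infty$ is not an equilibrium. For $d=4$, the solution
$\BB=(\hh,g,\alpha_1)$ satisfies \eqref{loss} in the same way. This proves (ii).

\step{9}{proof of {\rm(iv)}}
As in \cite{Rou}, the higher-gradient dissipation makes the velocity Lipschitz by the
energy bound alone. For $\varrho=0$, \eqref{weak1} means that
$\vv=\mathcal G*(\BB{\otimes}\BB)$ for a.a.\ $t$, where the Fourier coefficients of the
kernel $\mathcal G$ are $O(|\xi|^{1-2\gamma})$. For $\gamma\ge3$ this gives
$\mathcal G\in C^1$, and $\nabla\mathcal G$ has the modulus of continuity
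\[
C\sum_{\xi\in\mathbb Z^3\setminus\{0\}}|\xi|^{-4}\min(1,|\xi|s)\le C\mu(s),\qquad
\mu(s):=s\log({\rm e}+1/s).
\]
Since $\BB{\otimes}\BB\in L^\infty(0,\infty;L^1)$, we get $\vv\in L^\infty(0,\infty;C^1)$,
and $\nabla\vv$ has the modulus $C\mu$. The flow of $\vv$ thus consists of
volume-preserving $C^1$-diffeomorphisms. For a Lipschitz velocity, the linear system
\eqref{MHD2} has only one solution in $L^\infty(0,T;L^2)$, by the commutator lemma of
\cite{DL}. Hence $\BB\circ\XX_t=\FF\BB_0$ and
\[
\vv(t,x)=\int_{\T^3}\mathcal G\big(x-\XX_t(x')\big)\,
\big(\FF\BB_0\otimes\FF\BB_0\big)(t,x')\dd x' .
\]

We finish by the usual Lagrangian argument, cf.\ \cite{MP}. For two solutions with the same
$\BB_0$, lift the flows to $\R^3$ and put
$e(t)=\|\XX^1_t-\XX^2_t\|_{L^\infty}+\|\FF^1(t)-\FF^2(t)\|_{L^\infty}$. On a bounded time
interval, both $\FF^i$ are bounded, and the above formula gives
$\|\vv^1-\vv^2\|_{C^1}\le C\mu(e)$. The equations $\partial_t\XX_t=\vv\circ\XX_t$ and
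$\partial_t\FF=(\nabla\vv\circ\XX_t)\FF$ then yield $e(t)\le C\int_0^t\mu(e)\dd s$. By
Osgood's lemma, $e=0$, so the two solutions coincide.
\end{proof}

\begin{remark}[{\sl The defect stress}]
In Step~7 the stress $\BB{\otimes}\BB$ converges strongly in $L^1$ to the balanced stress
$(\hh,0){\otimes}(\hh,0)$. The limit field carries only the fraction $\overline\sigma^2$ of
it. The remainder is stored in infinitely fine layers of opposite orientation, and its
divergence is not a gradient. This remainder does not depend on $\delta$. If Step~7 is
applied to the straight jet instead, then $\vv$, $p$, and $\BB{\otimes}\BB$ are of class
$C^\infty$ and \eqref{loss} still holds, although the limit is then an equilibrium.
\end{remark}

\begin{remark}[{\sl Smooth data in three dimensions}]\label{rem-open}
We have not decided whether \eqref{loss}, or a non-equilibrium limit, can occur for
$\BB_0\in C^\infty(\T^3)$. By Theorem~\ref{thm}(iii), the flow of a smooth solution can
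mix. In the ansatz \eqref{ansatz}, however, only the sign $\sigma$ records this mixing,
and a continuous field cannot change its sign inside the jet. By Theorem~\ref{thm}(i) and
(ii), any positive result for smooth fields has to use both the regularity of the data and
the low dimension. The planar case is not covered either.
\end{remark}

{\small
\begin{thebibliography}{99}

\bibitem{Arn}
V.I.~Arnold. The asymptotic Hopf invariant and its applications.
{\it Selecta Math. Soviet.}, 5:327--345, 1986. (Russian original 1974.)

\bibitem{AK}
V.I.~Arnold and B.A.~Khesin. {\it Topological Methods in Hydrodynamics}.
Springer, New York, 1998.

\bibitem{BFV}
R.~Beekie, S.~Friedlander, and V.~Vicol. On Moffatt's magnetic relaxation equations.
{\it Comm. Math. Phys.}, 390:1311--1339, 2022.

\bibitem{Bre}
Y.~Brenier. Topology-preserving diffusion of divergence-free vector fields and magnetic
relaxation. {\it Comm. Math. Phys.}, 330:757--770, 2014.

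\bibitem{CV}
K.~Cieliebak and E.~Volkov. A note on the stationary Euler equations of hydrodynamics.
{\it Ergodic Theory Dynam. Systems}, 37:454--480, 2017.

\bibitem{CP}
P.~Constantin and F.~Pasqualotto. Magnetic relaxation of a Voigt--MHD system.
{\it Comm. Math. Phys.}, 402:1931--1952, 2023.

\bibitem{DL}
R.J.~DiPerna and P.-L.~Lions. Ordinary differential equations, transport theory and
Sobolev spaces. {\it Invent. Math.}, 98:511--547, 1989.

\bibitem{EP}
A.~Enciso and D.~Peralta-Salas. Obstructions to topological relaxation for generic
magnetic fields. {\it Arch. Ration. Mech. Anal.}, 249, 2025.

\bibitem{MP}
C.~Marchioro and M.~Pulvirenti. {\it Mathematical Theory of Incompressible Nonviscous
Fluids}. Springer, New York, 1994.

\bibitem{Mof85}
H.K.~Moffatt. Magnetostatic equilibria and analogous Euler flows of arbitrarily complex
topology. Part~1. Fundamentals. {\it J. Fluid Mech.}, 159:359--378, 1985.

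\bibitem{Mof21}
H.K.~Moffatt. Some topological aspects of fluid dynamics.
{\it J. Fluid Mech.}, 914:P1, 2021.

\bibitem{NS}
J.~Ne\v cas and M.~\v Silhav\'y. Multipolar viscous fluids.
{\it Quart. Appl. Math.}, 49:247--265, 1991.

\bibitem{Nun}
M.~N\'u\~nez. The limit states of magnetic relaxation.
{\it J. Fluid Mech.}, 580:251--260, 2007.

\bibitem{Rou}
T.~Roub\'\i\v cek. Quasistatic hypoplasticity at large strains Eulerian.
{\it J. Nonlinear Sci.}, 32:45, 2022.

\bibitem{SS}
F.~Schlenk and P.~Sicbaldi. Bifurcating extremal domains for the first eigenvalue of the
Laplacian. {\it Adv. Math.}, 229:602--632, 2012.

\bibitem{Tza}
A.E.~Tzavaras. Derivation of effective kinetic equations describing oscillations in
viscoelasticity and in compressible Navier--Stokes. Preprint arXiv:2604.13330, 2026.

\end{thebibliography}
}

\end{document}
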